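# Flow loops and the quantum invariants of all knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Reshetikhin–Turaev invariants of a knot are counts of periodic orbits of a flow in its complement. This holds for every knot, every simple Lie algebra and every color. The orbits are weighted by their linking and rotation numbers, and the Lie algebra enters only through its root system. In general the count is summed as a rational function, like a dynamical zeta function. For fibered knots it converges, and it gives the BPS $q$-series for every simple Lie algebra.

## 1. Introduction

The Alexander polynomial of a knot can be read off from a flow in its complement. For a fibered knot, it is essentially the inverse of the Lefschetz zeta function of the monodromy, which is a product over periodic orbits. Franks [Fra81] found that no fibration is needed. For a nonsingular Smale flow on $S^3$, he computed the Alexander polynomial of the attracting and repelling orbits from the way the saddle orbits link them.

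Quantum invariants [RT90] come from a different direction. They are defined on a knot diagram, using the $R$-matrix of a quantum group. Atiyah [Ati88] asked for a three-dimensional definition, and Witten [Wit89] answered with the Chern–Simons path integral.

Park [Par26], building on [CEL26], recently proposed a dynamical answer. He counts collections of periodic orbits of a Morse flow in a fibered knot complement, weighting each by a power of $q$ that records its self-linking. He conjectures that this count resums the Melvin–Morton–Rozansky (MMR) expansion of the colored Jones polynomials, and proves it for closures of homogeneous braids.

This picture has two limitations. It needs a fibration, and it is specific to $\mathfrak{sl}_2$. In higher rank, the skein-valued count of [CEL26] takes the colored HOMFLYPT polynomials of the orbits as input, so it presupposes the invariants one would like to define.

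**Question 1.1.** Are the quantum invariants of an arbitrary knot, for an arbitrary simple Lie algebra, counts of periodic orbits weighted by linking numbers?

We show that they are.

### Summary of main results

Let $\mathfrak g$ be a complex simple Lie algebra with positive roots $\Delta_+$, simple roots $\alpha_i$ and Weyl vector $\rho$. Short roots have $(\alpha,\alpha)=2$. For a dominant weight $\lambda$, let $J_\lambda(K;q)$ be the Reshetikhin–Turaev invariant of the $0$-framed knot $K$ colored by the irreducible representation of highest weight $\lambda$. It is normalized to be $1$ on the unknot, and a positive twist acts by $q^{(\lambda,\lambda+2\rho)/2}$.

We realize $K$ as a trajectory, running from infinity to infinity, of a nowhere vanishing vector field $v$ on $\mathbb R^3$. We call $v$ a *Markov flow* if its bounded trajectories are carried by a knot holder (Definition 2.1). Every knot has such flows. Choose a finite collection $\Gamma_\alpha$ of periodic orbits, with multiplicities, for each positive root $\alpha$, and sum over all choices:

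$$
\Phi_v(y,q,t)=\pm C_v\sum_{(\Gamma_\alpha)}\pm\, q^{\frac12\sum_{\alpha,\beta}(\alpha,\beta)\operatorname{lk}(\Gamma_\alpha,\Gamma_\beta)}\prod_{\alpha}q^{-(\rho,\alpha)\operatorname{rot}\Gamma_\alpha}\;y^{\operatorname{lk}(\Gamma_\alpha,K)\alpha}\;t^{\operatorname{ht}(\alpha)|\Gamma_\alpha|}.
$$

Here $\operatorname{rot}$ is a rotation number and $|\Gamma|$ is the number of returns to a cross-section. The signs and the monomial $C_v$ are given in Section 2. The $y^\mu$ are formal monomials, and the substitution $y=q^{-\lambda}$ means $y^\mu=q^{-(\lambda,\mu)}$.

**Theorem A.** *Let $v$ be a Markov flow for a knot $K$, and let $\omega\ne1$ be a root of unity of order prime to $6$. For every dominant weight $\lambda$, the series $\Phi_v(\omega^{-\lambda},\omega,t)$ is a rational function of $t$, regular at $t=1$, and*
$$\Phi_v(\omega^{-\lambda},\omega,1)=J_\lambda(K;\omega).$$

These values determine the Laurent polynomial $J_\lambda$. The count can also be summed order by order at $q=1$.

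**Theorem B.** *Write $\Phi_v=\sum_{d\ge0}\Phi_{v,d}(y,t)(q-1)^d$. Each $\Phi_{v,d}$ is a rational function, regular at $y=t=1$. For every dominant weight $\lambda$,*
$$J_\lambda(K;q)=\sum_{d\ge0}\Phi_{v,d}(q^{-\lambda},1)\,(q-1)^d\quad\text{in }\mathbb Q[[q-1]].$$

This property characterizes the MMR expansion of $K$ for $\mathfrak g$, whose rationality is known from [Roz98, GK04]. So Theorem B identifies that expansion with the flow loop count for every knot. Its term $d=0$ is a form of Franks's formula.

For fibered knots the regularization can be dropped.

**Theorem C.** *Let $K$ be fibered, and let $v$ be a generic flow transverse to the pages. Then $\Phi_v(y,q,1)$ is a monomial times a power series in the $y^{\alpha_i}$ with coefficients in $\mathbb Z[q^{\pm1}]$. It depends only on $K$ and $\mathfrak g$. Its expansion at $q=1$ is the MMR expansion of $K$ for $\mathfrak g$, expanded at $y^{\alpha_i}=0$.*

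Thus the BPS $q$-series predicted by Gukov and Manolescu [GM21], and in higher rank by Park [Par20], exists for all fibered knots and all $\mathfrak g$. For $\mathfrak{sl}_2$ it had been constructed for homogeneous braid closures [Par21] and for fibered knots with at most 12 crossings [OSSS25]. In that rank, Theorem C is the conjecture of [Par26] for knots (Remark 5.2).

The structure constants of $\mathfrak g$ appear nowhere in $\Phi_v$. The reason is a fixed point formula, Theorem 3.1. A graded braided Hopf algebra gives a state sum on any knot holder. We show that this sum localizes on the periodic orbits, where the product and coproduct drop out.

Several ideas used here have earlier sources.

- The reduction of Chern–Simons theory to a maximal torus is known for circle bundles [BT06]. Our formula may be seen as an analog for hyperbolic flows.
- Bialgebras were placed on knot holders in [KSS03]. Theorem 3.1 generalizes the fact that traces of Adams operators depend only on graded dimensions [AL15].
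- To compare two flows we use a version of Kuperberg's invariant [Kup96]. The exponent in it is modeled on the gradings of Heegaard Floer theory [Lip06, HR17]; see also [Les15].
- The $R$-matrix of Section 5 is that of [Ros98, GK23]. The factorization at roots of unity in Proposition 3.2 is modeled on [Wil22].
- The Hopf invariant, which enters $C_v$, is known to govern leading terms for fibered knots [OSSS25, LV26].

### Organization of the paper

Section 2 defines the count. Section 3 rewrites it as a state sum on a knot holder and proves the rationality statements. Section 4 shows that its value at a root of unity is independent of the flow. Section 5 computes that value for one flow and proves Theorems A, B and C.

### Future directions

- We regularize by the number of returns to a section. It would be interesting to use the actual periods and analytic continuation, as in Fried's conjecture on torsion.
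- For non-fibered knots we obtain the expansion at $q=1$ and the values at roots of unity, but not a $q$-series. We do not know whether some class of flows gives a canonical one.
- We treat only knots in $S^3$. We expect similar formulas for links and for closed 3-manifolds.

## 2. Colored count of flow loops

### 2.1. General setup

A *flow for $K$* is a nowhere vanishing vector field $v$ on $\mathbb R^3$, equal to $\partial_z$ outside a compact set, together with a trajectory from $z=-\infty$ to $z=+\infty$ whose closure in $S^3$ is isotopic to $K$. We call this trajectory $K$ as well. Let $h(v)$ be the Hopf invariant of $v/|v|:S^3\to S^2$.

Fix a horizontal vector $\xi_0$, and orient $v^\perp$ so that $v$ is its positive normal. Since $H^1_c(\mathbb R^3)=H^2_c(\mathbb R^3)=0$, the bundle $v^\perp$ has a nowhere vanishing section equal to $\xi_0$ at infinity, unique up to homotopy. We call it the *standard section*. Let $\operatorname{sl}(K)$ be the framing number it gives to $K$.

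A *flow loop* is a primitive periodic orbit. We assume that all of them, and their iterates, are nondegenerate. A saddle orbit is *positive* or *negative hyperbolic* according to the sign of its eigenvalues. Following [Par26], the other orbits are called *elliptic*.

Frame a hyperbolic loop $\gamma$ by its unstable line, and an elliptic loop by any line field. Let $\operatorname{lk}(\gamma,\gamma)\in\frac12\mathbb Z$ be the resulting self-linking number. Let $\operatorname{rot}\gamma\in\frac12\mathbb Z$ be the number of turns of the line relative to the standard section. The difference of these two numbers is an integer independent of the framing.

### 2.2. Markov flows

**Definition 2.1.** A *Markov flow* is a flow for $K$ together with a finite disjoint union $R$ of rectangles $R_i=[-1,1]^2$, positively transverse to $v$ and disjoint from $K$, with the following properties.

1. Every bounded half-trajectory meets $R$.
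2. The domain of the first return map of $R$ is a finite union of disjoint vertical strips that miss the left and right sides. The flow carries each of them onto a horizontal strip that misses the top and bottom sides.
3. The return map preserves and expands a horizontal cone field. Its inverse does the same for a disjoint vertical cone field.

This is the usual normal form for a flow whose bounded trajectories form a one-dimensional hyperbolic set of saddle type [Bow72, BB02]. Collapsing the stable direction gives a knot holder $\mathcal H$, with one branch line for each rectangle and one strip for each strip above. The flow loops correspond to primitive closed paths of strips. They can be isotoped simultaneously onto $\mathcal H$, with their framings [BW83].

The functions $\operatorname{rot}\gamma$ and $\operatorname{lk}(\gamma,K)$, and the number of returns $|\gamma|$, are given by cocycles on $\mathcal H$. Let $n_a$ be the value on a strip $a$ of the cocycle $\operatorname{lk}(\cdot,K)$. Set $M(x)_{ij}=\sum_a\pm x^{n_a}$, summed over the strips from $R_i$ to $R_j$, with sign $+$ if $a$ preserves the horizontal orientation. Expanding $\log\det$ as a sum over closed paths gives
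$$\det(1-tM(x))=\prod_\gamma\big(1\mp x^{\operatorname{lk}(\gamma,K)}t^{|\gamma|}\big),\tag{2.1}$$
with the upper sign for positive hyperbolic loops. Put
$$\varepsilon=\det(1-M(1)),\qquad D(y,t)=\prod_{\alpha\in\Delta_+}\det\big(1-t^{\operatorname{ht}\alpha}M(y^\alpha)\big).$$
Lemma 4.5 shows that $\varepsilon=\pm1$.

Our examples come from a standard construction (compare [Par26, §3.2]). Take a gradient field on a surface $F$ whose unstable arcs end in an attracting region $F_+$. Thicken the parts of these arcs outside $F_+$ to thin rectangles. Follow a generic map that preserves $F_+$ by a long run of the gradient flow. The composite sends $F_+\cup R$ into itself and satisfies (2) and (3). It has one strip for each point where the image of an unstable arc crosses a stable arc.

If $K$ is fibered, we also consider flows *transverse to the pages*. This means that $df(v)>0$ for a fibration $f:\mathbb R^3\setminus K\to S^1$, where $(f,v)=(\vartheta+z,\partial_z)$ in cylindrical coordinates near infinity and along $K$. Such a flow may have elliptic loops. Every loop links $K$ positively, and generically there are finitely many with each linking number. For these flows we put $|\gamma|=\operatorname{lk}(\gamma,K)$ and $\varepsilon=\det(1-\varphi_*)$, where $\varphi_*$ is the monodromy on $H_1$ of a page.

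### 2.3. The count

Let $Q$ be the root lattice and $Q_+$ its positive cone. Define integers $c_\gamma(\mu)$ by
$$\sum_{\mu\in Q_+}c_\gamma(\mu)x^\mu=\prod_{\alpha\in\Delta_+}\frac1{1-x^\alpha},\qquad\prod_{\alpha\in\Delta_+}\frac1{1+x^\alpha},\qquad\prod_{\alpha\in\Delta_+}(1-x^\alpha)\tag{2.2}$$
for $\gamma$ positive hyperbolic, negative hyperbolic and elliptic, respectively.

A *coloring* is a finite sum $\kappa=\sum\kappa_\gamma\gamma$ of flow loops with $\kappa_\gamma\in Q_+$. We extend $\operatorname{rot}$ and $\operatorname{lk}(\cdot,K)$ linearly, and put
$$\operatorname{lk}(\kappa,\kappa)=\sum_{\gamma,\gamma'}(\kappa_\gamma,\kappa_{\gamma'})\operatorname{lk}(\gamma,\gamma'),\qquad|\kappa|=\sum_\gamma\operatorname{ht}(\kappa_\gamma)|\gamma|.$$

**Definition 2.2.** Let $C_v=q^{2(\rho,\rho)h(v)}y^{\operatorname{sl}(K)\rho}$. The *colored flow loop count* is
$$\Phi_v(y,q,t)=\varepsilon^{|\Delta_+|}\,C_v\sum_\kappa\Big(\prod_\gamma c_\gamma(\kappa_\gamma)\Big)\,q^{\frac12\operatorname{lk}(\kappa,\kappa)-(\rho,\operatorname{rot}\kappa)}\,y^{\operatorname{lk}(\kappa,K)}\,t^{|\kappa|}.$$

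Expanding (2.2) and writing $\kappa=\sum\alpha\,\Gamma_\alpha$ gives the formula in the introduction.

**Lemma 2.3.** *The count does not depend on the framings of the elliptic loops, and it contains only integer powers of $q$.*

*Proof.* Adding a half-twist to the framing of a loop of color $\mu$ changes the exponent of $q$ by half of $\delta(\mu)=\frac12(\mu,\mu)-(\rho,\mu)$. By the Weyl denominator formula, the third series in (2.2) is supported on $\rho-W\rho$, where $\delta$ vanishes. The second series equals $\prod(1-x^\alpha)/(1-x^{2\alpha})$. So it is supported on $\rho-W\rho+2Q$, where $\delta$ is even. Modulo integers we may therefore use integer framings throughout, and for these the exponent is an integer. ∎

## 3. Hopf algebra state sums on knot holders

### 3.1. The algebras

We work with $Q$-graded vector spaces. Write $|a|$ for the degree of $a$, and $(a,b)$ for $(|a|,|b|)$. The braiding is $a\otimes b\mapsto q^{(a,b)/2}\,b\otimes a$. We use Sweedler's notation $\Delta a=\sum a_1\otimes a_2$.

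Let $U$ be the positive part of the quantum group. It is a Hopf algebra in this category, generated by primitive elements $\theta_i$ of degree $\alpha_i$. It has an involution $\iota$ with $\iota\theta_i=-\theta_i$ that reverses both product and coproduct [Lus93, §1.2]. In degree $\mu$ the antipode is
$$S=q^{(\mu,\mu)/4-(\rho,\mu)/2}\,\iota.\tag{3.1}$$

By the PBW theorem, $U$ is a flat deformation of $U(\mathfrak n)$ once the quantum integers $[2]$ and $[3]$ are inverted. The trace of an involution is an integer, so it can be computed at $q=1$. There $\iota$ acts on $\operatorname{Sym}^k\mathfrak n$ by $(-1)^k$. Hence *the graded traces of $1$ and $\iota$ on $U$ are the first two series in* (2.2).

From now on $\omega$ is a root of unity of order $r>1$ prime to $6$. Exponents of $\omega$ are read in $\mathbb Z/r$, where $2$ is invertible. At $q=\omega$, the $r$-th powers of the root vectors generate a central Hopf subalgebra $\mathcal Z\subset U$. It is a polynomial ring, $U$ is free over it, and the quotient $\mathsf u=U/\mathcal Z_+U$ is the positive part of the small quantum group [DP93, AS10].

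On $\mathcal Z$ the braiding is trivial and $\iota=S$, so $\iota$ acts by $-1$ on $\mathcal Z_+/\mathcal Z_+^2$. An $\iota$-stable graded complement to $\mathcal Z_+U$ gives an equivariant isomorphism $U\cong\mathcal Z\otimes\mathsf u$. So the graded traces of $1$ and $\iota$ on $\mathsf u$ are
$$\prod_{\alpha}\frac{1-x^{r\alpha}}{1-x^\alpha}\qquad\text{and}\qquad\prod_\alpha\frac{1+x^{r\alpha}}{1+x^\alpha}.\tag{3.2}$$

### 3.2. State sum and localization

Let $H$ be $U$, its graded dual, or $\mathsf u$. Draw a diagram of $\mathcal H$ in which the strips lie flat except for half-twists. At each branch line, let the flow point up the page and let each incoming strip lie over those to its right.

A *state* $\mu$ assigns $\mu_a\in Q_+$ to each strip $a$, so that the incoming and outgoing totals agree at each branch line. Put the space $H_{\mu_a}$ on the strip $a$. Let $W_H(\mu)$ be the contraction of the following tensors, with ordinary vector space traces.

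- At a branch line, multiply the incoming factors from left to right. Then distribute the product over the outgoing strips, from left to right, by the iterated coproduct.
- At a crossing of sign $\pm$ between strips $a$ and $b$, multiply by $q^{\pm(\mu_a,\mu_b)/2}$.
- At a half-twist of sign $\pm$, apply $q^{\pm(\mu_a,\mu_a)/4}\,\iota$.

For $\mathfrak{sl}_2$, in the basis of divided powers, these are the weights of [Par26, §3.4]. A coloring $\kappa$ determines a state, by adding the colors that pass along each strip. We then write $\kappa\mapsto\mu$.

**Theorem 3.1.** *Let $\iota_\gamma$ be the identity if $\gamma$ is positive hyperbolic, and $\iota$ if it is negative hyperbolic. Then*
$$W_H(\mu)=\sum_{\kappa\mapsto\mu}q^{\frac12\operatorname{lk}(\kappa,\kappa)}\prod_\gamma\operatorname{tr}\big(\iota_\gamma\mid H_{\kappa_\gamma}\big).$$

*Proof.* Slit $\mathcal H$ backward from each gap between outgoing strips, through the branch line and along the whole length of all incoming strips. The result $\mathcal H'$ carries the same framed loops. It has a branch line for each strip of $\mathcal H$, and a strip for each path of length two.

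The slitting moves the coproducts backward through the tensor network. Moving them through a branch line is the bialgebra axiom
$$\Delta(ab)=\sum q^{(a_2,b_1)/2}\,a_1b_1\otimes a_2b_2,$$
whose power of $q$ is the weight of the new positive crossing. Slitting a half-twist produces a crossing and two half-twists. The weights agree because $\iota$ reverses the coproduct and $(\mu,\mu)/4$ is quadratic. At crossings we use bilinearity, and at the start of a strip coassociativity. Hence $W_H(\mu)$ is the sum of $W_H(\mu')$ over the states $\mu'$ of $\mathcal H'$ lying over $\mu$.

Let $n=\sum_a\operatorname{ht}\mu_a$, and repeat this $k\ge n^2$ times. The branch lines now correspond to paths of length $k$ in $\mathcal H$. In a state over $\mu$, each strip with nonzero label lies on a closed path of such strips, of length at most $n$. Two such paths through one branch line give periodic sequences of strips of $\mathcal H$ that agree in $k$ consecutive places. Their periods are at most $n$, so they are equal.

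The support of the state is therefore a disjoint union of simple closed paths, each following one flow loop. Thus states over $\mu$ are the same as colorings $\kappa\mapsto\mu$.

Since $H_0$ is the ground ring, strips labeled $0$ can be erased. What remains is a union of twisted bands along the flow loops. Their crossings and half-twists give $q^{\frac12\operatorname{lk}(\kappa,\kappa)}$, and the band along $\gamma$ gives the trace of $\iota_\gamma$. ∎

### 3.3. Rationality

The functions $\operatorname{rot}\kappa$, $\operatorname{lk}(\kappa,K)$ and $|\kappa|$ depend only on the state of $\kappa$. Put
$$P_{v,H}(y,t)=C_v\sum_\mu W_H(\mu)\,q^{-(\rho,\operatorname{rot}\mu)}\,y^{\operatorname{lk}(\mu,K)}\,t^{|\mu|}.$$
By Theorem 3.1, $\Phi_v=\varepsilon^{|\Delta_+|}P_{v,H}$ when $H$ is $U$ or its dual. For $H=\mathsf u$ we write $P_v$. It is a polynomial in $t$ and $y^{\pm1}$, because $\mathsf u$ is finite-dimensional.

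**Proposition 3.2.** $\ \Phi_v(y,\omega,t)=\varepsilon^{|\Delta_+|}P_v(y,t)/D(y^r,t^r)$.

*Proof.* Factor the first two series of (2.2) as (3.2) times $\prod_\alpha(1\mp x^{r\alpha})^{-1}$. This writes colorings as $\kappa'+r\kappa''$, and the power of $\omega$ does not depend on $\kappa''$. The sum over $\kappa'$ gives $P_v$, by Theorem 3.1. The sum over $\kappa''$ gives $1/D(y^r,t^r)$, by (2.1). ∎

**Proposition 3.3.** *Each $\Phi_{v,d}$ is a polynomial in $t$ and $y^{\pm1}$ with integer coefficients, divided by a power of $D(y,t)$.*

*Proof.* Put $q=e^\hbar$, and let $H$ be the graded dual of $U$ over $\mathbb Q[[\hbar]]$. Then $A=H/\hbar H$ is the ring of functions on the unipotent group of $\mathfrak n$. It is a polynomial ring with one generator in each degree $\alpha\in\Delta_+$.

By the Hochschild–Kostant–Rosenberg theorem, polydifferential cochains compute the Hochschild cohomology of $A$. So there is a graded identification $H\cong A[[\hbar]]$ in which each coefficient of the product is bidifferential. The coproduct is an algebra map and $\iota$ is an algebra anti-map. By induction on the order, each of their coefficients has bidifferential Hochschild coboundary. Each is therefore a differential operator along the corresponding classical map. The coefficients of the powers of $q$ in the state sum are polynomials in the degrees, so they are differential operators too.

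Now $P_{v,H}/C_v$ is the trace of an operator on the tensor product of one copy of $H$ for each strip. Let $\zeta_1,\dots,\zeta_m$ be the generators of all these copies of $A$. Each $\hbar$-coefficient of the operator is a finite sum of terms
$$f\longmapsto\psi\cdot(\partial^kf)\circ\phi .$$
Here $k$ is a multi-index, $\psi$ is a polynomial, and $\phi$ is the polynomial map given by the network at $q=1$. Their coefficients lie in $\mathbb Q[y^{\pm1},t]$, and those of $\phi$ are divisible by $t$. Moreover $\phi(0)=0$. On generators of degree $\alpha$, the linear part of $\phi$ is the weighted transition matrix of the strips. Hence $\det(1-d\phi_0)=D(y,t)$.

For small $t$,$$\sum_{l}[\zeta^l]\big(\psi\cdot(\partial^k\zeta^l)\circ\phi\big)=\frac{k!}{(2\pi i)^m}\oint_{|\zeta_j|=1}\frac{\psi\,d\zeta}{\prod_j(\zeta_j-\phi_j)^{k_j+1}}.$$
This is a residue at the origin. In the coordinates $\zeta'=\zeta-\phi(\zeta)$, it equals $\partial_{\zeta'}^k\big(\psi/\det(1-d\phi)\big)$ at $\zeta'=0$. That is a polynomial divided by a power of $D$.

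The same then holds for $\Phi_{v,d}$. Its numerator has integer coefficients, because $D$ and the power series $\Phi_{v,d}$ do. ∎

## 4. Independence of the flow

In this section $q=\omega$ and $\lambda$ is fixed. We show that $P_v(\omega^{-\lambda},1)$ depends only on $K$. To do so, we block each rectangle with a pair of zeros. This turns $v$ into a gradient flow, and gradient flows can be compared by Heegaard moves.

By (3.2), the top degree of $\mathsf u$ is $\tau=2(r-1)\rho$. Thus $\tau\equiv-2\rho$ modulo $rQ$.

### 4.1. A quadratic function for gradient flows

A *gradient flow for $K$* is a Morse–Smale vector field $v$, equal to $\partial_z$ at infinity and having $K$ as a trajectory, that is gradient-like for a Morse function. We require the function to equal $z$ at infinity and to have critical points of index 1 and 2 only. A *flow line* is a trajectory joining two zeros.

A *labeling* assigns $\mu_\gamma\in Q_+$ to each flow line, with total $\tau$ at every zero. It also assigns $\mu_K=-\lambda$ to $K$. We regard it as a 1-chain $\mu$.

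Choose a generic nowhere vanishing field $\xi$, equal to $\xi_0$ at infinity and homotopic to $\xi_0$ through such fields. At each zero it coorients the two-dimensional invariant manifold. Let $\ell_\pm$ be the closure of the set where $v$ is a positive or negative multiple of $\xi$. Orient $\ell=\ell_++\ell_-$ as the zero set of the projection of $\xi$ to $v^\perp$.

In the local model $v=\pm(X,Y,-z)$, $\xi=\partial_z$, the chain $\ell$ is the $z$-axis, oriented by the flow. In general, each of $\ell_\pm$ has one end at each zero, incoming at index 1 and outgoing at index 2. The two ends lie on opposite sides of the invariant surface. Hence $\mu-2\rho\ell_\pm$ are cycles modulo $r$.

Choose a field $\nu$ transverse to the flow lines and pointing to the side of $\ell_-$ at each zero. Along $K$, let $\nu$ be the Seifert framing. Pushing along $\nu$ gives a cycle $\mu^\nu-2\rho\ell_-$ disjoint from $\mu-2\rho\ell_+$.

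In the normal plane of a flow line $\gamma$, the unstable and stable manifolds of its endpoints give transverse lines $E^u$ and $E^s$. Let $\eta$ be $\xi$ or $\nu$. *Straighten* $\eta$ at the start of $\gamma$ by turning it onto $E^s$ without crossing $E^u$. Straighten it at the end by turning it onto $E^u$ without crossing $E^s$. Let $\operatorname{tw}_\gamma\eta\in\frac14+\frac12\mathbb Z$ be the number of turns it then makes relative to these lines. On $K$, count turns relative to the Seifert framing. Define
$$I(\mu)=\tfrac12\operatorname{lk}(\mu-2\rho\ell_+,\ \mu^\nu-2\rho\ell_-)+\sum_\gamma\Big((\rho,\mu_\gamma)\operatorname{tw}_\gamma\xi-\tfrac12(\mu_\gamma,\mu_\gamma)\operatorname{tw}_\gamma\nu\Big)\in\mathbb Z/r.\tag{4.1}$$
The sum includes $K$. The number $(\lambda,\lambda)$ occurs with coefficient zero.

**Lemma 4.1.** *The number $I(\mu)$ is independent of $\nu$, and depends on $\xi$ only through the coorientations at the zeros. It is constant in any family of vector fields along which $K$ persists, the zeros remain hyperbolic, and the flow lines with nonzero label remain transverse.*

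*Proof.* A full twist of $\nu$ along $\gamma$ adds $(\mu_\gamma,\mu_\gamma)$ to the linking number and $1$ to $\operatorname{tw}_\gamma\nu$. These changes cancel.

In a generic family $(v,\xi)$ that preserves the coorientations, $\ell_+$ and $\ell_-$ sweep out cobordisms that meet only at the zeros. So the only event to consider is $\ell_\pm$ crossing some $\gamma$. This changes $\operatorname{tw}_\gamma\xi$ by $\pm1$ and the first term of (4.1) by $\mp(\rho,\mu_\gamma)$, and again the changes cancel. Finally, two choices of $\xi$ with the same coorientations are joined by such a family, because $S^2$ is simply connected. ∎

A level surface $\Sigma$ between the two indices, cooriented by the flow, carries a Heegaard diagram. The unstable manifolds cut out the *$A$-curves* and the stable manifolds cut out the *$B$-curves*. The intersection points are the flow lines.

A *domain* $\mathcal D$ is a $Q$-linear combination of the bounded regions of the diagram. Write $\partial_A\mathcal D$ for the part of its boundary on the $A$-curves. Let $n_\gamma(\mathcal D)$ be the average of its four multiplicities at $\gamma$, and let $n_K(\mathcal D)$ be its multiplicity at $K\cap\Sigma$. Let $e$ be the Euler measure, which on a region is $\chi-\frac14\#\{\text{corners}\}$. Since $H_1(\mathbb R^3)=0$, any two labelings differ by $\partial\partial_A\mathcal D$ for some domain.

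**Lemma 4.2.** *If $\mu'-\mu=\partial\partial_A\mathcal D$, then*
$$I(\mu')-I(\mu)=\tfrac12\sum_\gamma\big(\mu_\gamma+\mu'_\gamma,\ n_\gamma(\mathcal D)\big)-\big(\rho,e(\mathcal D)\big).$$

*Proof.* Put $c=\mu'-\mu$ and $\bar\mu=\frac12(\mu+\mu')$. The cycle $c$ bounds the 2-chain $\mathcal S$ obtained from $\mathcal D$ by coning off its boundary arcs along the flow, inside the invariant manifolds.

Choose $\nu$ to stay in one quadrant between $E^u$ and $E^s$ along each flow line. Then the pushoffs $\gamma^{\pm\nu}$ meet $\mathcal S$ only on $\Sigma$, in two opposite quadrants. Let $n'$ be the sum of the multiplicities of $\mathcal D$ in these quadrants, and $n''$ the sum in the other two. We have $\operatorname{tw}_\gamma\nu=\pm\frac14$ and $c_\gamma=\pm(n'-n'')$, with the same sign. So the terms of (4.1) that are quadratic in $\mu$ change by
$$\sum_\gamma\big(\bar\mu_\gamma,\ \tfrac12n'-\tfrac14(n'-n'')\big)=\sum_\gamma\big(\bar\mu_\gamma,n_\gamma(\mathcal D)\big).$$

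The linear terms change by $(\rho,\ \sum c_\gamma\operatorname{tw}_\gamma\xi-\mathcal S\cdot\ell)$. Here $\mathcal S\cdot\ell$ counts the zeros of the projection of $\xi$ to $v^\perp$ on $\mathcal S$. The flow identifies this bundle with $T\Sigma$, and it identifies $E^u$ and $E^s$ with the tangents of the curves. The Poincaré–Hopf theorem, applied to each region, gives $\mathcal S\cdot\ell=\sum c_\gamma\operatorname{tw}_\gamma\xi+e(\mathcal D)$. ∎

### 4.2. State sum on a Heegaard diagram

Put $a*b=q^{-(a,b)/4}ab$. This product is associative, and $\iota$ reverses it. By (3.1), the Hopf axioms become
$$\Delta(a*b)=\sum q^{[(a_2,b_1)-(a_1,b_2)]/4}\,(a_1*b_1)\otimes(a_2*b_2),\tag{4.2}$$
$$\sum q^{(|a_2|,\,|a|-2\rho)/4}\,a_1*\iota a_2=0\qquad\text{if }|a|\neq0.\tag{4.3}$$
By (3.2), the spaces $\mathsf u_\tau$ and $\mathsf u_{\tau-\alpha_i}$ are lines. Let $\Lambda$ span $\mathsf u_\tau$, and let $\int a$ be the coefficient of $\Lambda$ in $a$.

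**Lemma 4.3.** *We have $\iota\Lambda=\Lambda$ and $\int a*b=\int b*a$, and the tensor $\Delta\Lambda$ is symmetric. Moreover*
$$\sum\Big(\int a*\iota\Lambda_1\Big)\Lambda_2=a.\tag{4.4}$$

*Proof.* Apply (4.2) to $\Lambda*\theta_i=0$ and $\theta_i*\Lambda=0$. Since $(\tau+\alpha_i,\alpha_i)\equiv0$, the powers of $q$ cancel in each bidegree. We get
$$\sum\Lambda_1\otimes\Lambda_2*\theta_i=-\sum\Lambda_1*\theta_i\otimes\Lambda_2,\qquad\sum\Lambda_1\otimes\theta_i*\Lambda_2=-\sum\theta_i*\Lambda_1\otimes\Lambda_2.$$
Iterating the first identity gives $\sum\Lambda_1\otimes\Lambda_2*a=\sum\Lambda_1*\iota a\otimes\Lambda_2$. Taking $a=\Lambda$ gives $\iota\Lambda=\Lambda$. Applying $\int$ to the first factor then gives (4.4).

In bidegree $(\alpha_i,\tau)$, the two identities show that $\theta_i$ commutes with a generator of $\mathsf u_{\tau-\alpha_i}$. Hence $\int$ is a trace.

The form $\int a*b$ is therefore $\iota$-invariant. So is its inverse, which is $\sum\iota\Lambda_1\otimes\Lambda_2$ by (4.4). Thus $\Delta\Lambda=(\iota\otimes\iota)\Delta\Lambda$, and this is the flip of $\Delta\iota\Lambda=\Delta\Lambda$. ∎

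Following Kuperberg, we define a scalar $T(\mu)$ for each labeling. Orient all curves and choose a starting point on each. Distribute a copy of $\Lambda$ over the intersection points of each $A$-curve by the iterated coproduct, keeping the components of degree $\mu_\gamma$. Apply $\iota$ at the points where the intersection $(A,B)$ is negative. Multiply with $*$ along each $B$-curve, and apply $\int$. By Lemma 4.3, the result does not depend on the orientations or the starting points. Put
$$Z(v)=\sum_\mu q^{I(\mu)}\,T(\mu).$$

**Lemma 4.4.** *The sum $Z(v)$ is unchanged by finger moves, and by handle slides along bands that miss the other curves. Both moves are taken away from $K$ and infinity, and the coorientations are carried along.*

*Proof.* Each move is realized by a family of vector fields in which the old flow lines persist. By Lemma 4.1, the labelings that vanish on the new intersection points contribute the old sum. We show that the other labelings contribute zero.

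*Finger move.* There is a new bigon. Orient its $A$-side as its boundary, and its $B$-side in the parallel direction. Then its first corner is positive and its second corner is negative. Fix the sum $m$ of their labels, and fix all other labels. By Lemma 4.2, $I$ depends on the second label $\mu_2$ through $\frac14(\mu_2,m-2\rho)$. By (4.3), the sum over $\mu_2$ vanishes when $m\neq0$.

*Handle slide.* Suppose $B_1$ slides over $B_2$. Each intersection point on $B_2$ acquires a twin on the new $B_1$, and consecutive twin pairs span thin rectangles. Orient the two curves in parallel and start both at the band. Fix the total label of each twin pair, the total $m$ of the new labels, and all other labels.

The remaining choices differ by combinations of the thin rectangles. By Lemma 4.2, adding $\delta$ times one rectangle changes $I$ by a quarter of the inner product of $\delta$ with the sum of its four corner labels. The exponent in (4.2) changes by the same amount, and so does the exponent in its iterate for several factors.

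The sum over these choices therefore puts on the two parallel curves a multiple of one component of $\Delta(a^1*\dots*a^k)$. Here $a^j$ is the factor that the $A$-curve delivers to the $j$-th twin pair, with $\iota$ applied at negative pairs. This product has degree $\tau+m$, so it vanishes when $m\ne0$.

For a slide of $A$-curves, the same comparison produces an iterated coproduct of $a*\Lambda$ or $\Lambda*a$, with $|a|=m$. This also vanishes when $m\neq0$. ∎

### 4.3. Plugs

Let $v$ be a Markov flow. Thicken each rectangle to a thin flow box with coordinates $(X,Y,s)\in[-1,1]^2\times[0,1]$. After rescaling, $v=\partial_s$ there. Replace $v$ in each box by
$$\hat v=g\,\partial_s+L\chi\cdot(X\partial_X-Y\partial_Y).$$
Here $L$ is large, and $\chi\ge0$ is a cutoff equal to $1$ outside a thin collar of the boundary. The function $g\le1$ equals $1$ away from the center of the box. It is negative exactly inside a small convex ball of revolution about the axis $X=Y=0$, centered at the center of the box. It vanishes transversally on the boundary of this ball, and depends only on $s$ near the two poles.

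The lower pole is a zero of index 2, with stable manifold in $\{X=0\}$. The upper pole is a zero of index 1, with unstable manifold in $\{Y=0\}$. The axis between them is a flow line $\sigma$, directed downward.

**Lemma 4.5.** *The field $\hat v$ is a gradient flow for $K$. Its flow lines are the lines $\sigma$ and one line along each strip of $\mathcal H$. Moreover $\varepsilon=\pm1$.*

*Proof.* In a box, $|X|$ does not decrease and $|Y|$ does not increase. A half-trajectory that stays in the box converges to a pole.

A trajectory that crosses the box first reaches $s=\frac12$ at a definite distance from the axis. Since $g\le1$, it spends a definite time in the box before and after this moment. For large $L$, it therefore enters near $|Y|=1$ or leaves near $|X|=1$. By Definition 2.1, it then comes directly from infinity or goes directly to infinity.

It follows that every half-trajectory converges to a zero or escapes, and that no connection between zeros crosses a box. Apart from the lines $\sigma$, a connection therefore leaves one box on $\{Y=0\}$ and enters the next on $\{X=0\}$. By the cone conditions there is exactly one for each strip, and it is transverse. For large $L$ it stays close to the axis near the balls, so it joins an upper pole to a lower pole. A field with these properties is gradient-like [Sma61].

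Orient the $A$-curves by increasing $X$ on the outgoing side, and the $B$-curves by increasing $Y$ on the incoming side. Each $\sigma$ is then a negative intersection point, and the intersection matrix is $M(1)-1$. It is unimodular because $H_1(\mathbb R^3)=0$. ∎

**Lemma 4.6.** *For any choice of coorientations, $Z(\hat v)=P_v(\omega^{-\lambda},1)$.*

*Proof.* A labeling $\hat\mu$ of $\hat v$ is given by a state $\mu$ of $\mathcal H$. The label of $\sigma$ is $\tau-m$, where $m$ is the total label at the corresponding branch line. States for which some $\tau-m$ is not in $Q_+$ have $W_{\mathsf u}(\mu)=0$.

By (4.4), contracting along $\sigma$ passes the $*$-product of the incoming factors to the outgoing coproduct. So $T(\hat\mu)$ is the network of Section 3.2, with the product $*$ and with no powers of $q$ at crossings and half-twists. We show that $I(\hat\mu)$ supplies the missing powers.

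In each box take $\xi=(-1,-1,0)$ and $\nu=(1,-1,0)$. Seen from the direction $\nu$, both $X$ and $Y$ increase to the right, and each incoming strip lies over those to its right. So we may use a diagram of $\mathcal H$ as in Section 3.2, with $\nu$ as the blackboard normal.

The chains $\ell_\pm$ of $\hat v$ are those of $v$, together with two meridians of each ball. These lie in the plane $X+Y=0$, with $\ell_-$ on the side of $\nu$. Each meridian can be pushed across a half-disk onto the axis without meeting the other cycle. The axis then carries $m$ upward, and $\hat\mu$ becomes the cycle $\mu-\lambda K$. Since $\operatorname{lk}(\ell_+,\ell_-)=h(v)$ for the field $v$, the first term of (4.1) is
$$\tfrac12\operatorname{lk}(\mu,\mu^\nu)-(\lambda,\operatorname{lk}(\mu,K))-\big(\rho,\operatorname{lk}(\mu-\lambda K,\ell)\big)+2(\rho,\rho)h(v).$$
Its first summand is the total exponent of the crossings.

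Now consider the second term of (4.1), leaving aside $\sigma$ and the straightening. The turns of $\nu$ along the strips give the exponents of the half-twists. Along any cycle $c$, the field $\xi$ makes $\operatorname{lk}(c,\ell)$ turns relative to the standard section. So the turns of $\xi$ combine with the third summand above to give
$$-(\rho,\operatorname{rot}\mu)-(\lambda,\rho)\operatorname{sl}(K).$$

Straightening adds $\frac18$ to $\operatorname{tw}\nu$ and $-\frac18$ to $\operatorname{tw}\xi$ at each end of each strip. Also $\operatorname{tw}_\sigma\nu=-\frac14$ and $\operatorname{tw}_\sigma\xi=\frac14$. With $a$ running over the strip ends at one box, the remaining contribution of that box is
$$-\tfrac14(\rho,m)-\tfrac14(\rho,2\rho+m)+\tfrac18(2\rho+m,2\rho+m)-\tfrac1{16}\sum_a(\mu_a,\mu_a)=\tfrac18(m,m)-\tfrac1{16}\sum_a(\mu_a,\mu_a).\tag{4.5}$$
Each strip has two ends. So the sum of (4.5) over all boxes is $\frac14\sum(\mu_a,\mu_{a'})$, taken over unordered pairs of strips entering the same branch line. This is the exponent that converts $*$ into the original product. Hence $q^{I(\hat\mu)}T(\hat\mu)$ is the term of $\mu$ in $P_v(\omega^{-\lambda},1)$.

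The other coorientations at a box are obtained by reflecting $X$ or $Y$. This at most reverses the sign of (4.5), which is zero for $\mu=0$. So $I(\hat0)$ does not depend on the coorientations. By Lemma 4.2, neither does any $I(\hat\mu)$. ∎

**Theorem 4.7.** *The number $P_v(\omega^{-\lambda},1)$ is the same for all Markov flows for $K$.*

*Proof.* We use the Reidemeister–Singer theorem for knots, in its Morse-theoretic form [OS04, JTZ21]. Any two gradient flows for $K$ are related by deformations through gradient flows, the moves of Lemma 4.4, stabilizations, and their inverses.

Deformations preserve $Z$, by Lemma 4.1. A stabilization inserts a plug in a flow box that misses $K$ and all invariant manifolds. The only new flow line is $\sigma$, with label $\tau$. It contributes $\int\iota\Lambda=1$ to $T$. By the computation leading to (4.5), with $m=0$, it contributes nothing to $I$, for any coorientations. Now apply Lemma 4.6 at both ends. ∎

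## 5. Quantum group invariants from flow loops

### 5.1. A Markov flow from a braid

Let $K$ be the closure of any braid, with $n$ strands and writhe $w$. Place the closed braid in a solid torus of revolution $F\times S^1$ about a vertical axis, where $F$ is a rectangle. Let it run counterclockwise as seen from $z=+\infty$.

We draw all pictures as seen from $z=-\infty$. The braid then closes up on the right, and its first strand is outermost. We draw the cross-section $F$ with the viewer at the top, so that $\partial_z$ points down.

Put the $n$ points of the braid in a row in $F$. Join each to the bottom edge by an arc that goes a little to the left and then down. There is a gradient field on $F$, equal to $\partial_z$ near $\partial F$, that has these points as sinks and these arcs as the unstable manifolds of its saddles. Let $F_+$ consist of a collar of the bottom edge and small disks around the points.

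Let $v=\partial_z$ outside the solid torus. Inside, let $v$ be the rotation about the axis, cut off near $\partial F$, plus a field tangent to $F$ that equals $\partial_z$ near $\partial F$. This field performs the half-turns of the braid in order. It then performs one extra step, which slides the first point and its arc into the bottom collar and brings a new point down from the top. Each step is followed by a long run of the gradient flow.

The trajectory through the points is the knot $K$, cut open along its outermost strand. Every trajectory that enters $F_+$ escapes. So the construction of Section 2.2 makes $v$ a Markov flow, with $n$ rectangles after each step. In particular, every knot has a Markov flow.

**Proposition 5.1.** *For this flow, $P_v(\omega^{-\lambda},1)=J_\lambda(K;\omega)$.*

*Proof.* **Step 1: The state sum.** The field $v$ is never a negative multiple of $\partial_z$. Hence $h(v)=0$, and the standard section is obtained from $\xi_0$ by the shortest rotation taking $\partial_z$ to the direction of $v$. It makes $-1$ turn relative to the blackboard framing on each circuit of the axis. Thus $\operatorname{sl}(K)=w-n+1$, and $\operatorname{rot}\gamma$ is the number of circuits plus half the signed number of half-twists. By (3.1), the second summand changes the weight of a half-twist into $S^{\pm1}$.

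The knot holder has a flat strip to the left of each strand. A positive half-turn takes the right arc to the left arc. It takes the left arc, read from the bottom edge, to a path with three parts. The path runs along the upper side of the left arc, goes around the left point and back along the lower side, and then follows the right arc.

So the left strip splits into three. The first part joins the right strip from the left. The second part passes over the right strip and the understrand, makes a positive half-twist, and returns beneath the understrand to join from the right. The third part follows the overstrand. Computing $\operatorname{lk}(\cdot,K)$ from the passes over $K$, we obtain the operator
$$\check R(a\otimes b)=\sum q^{(|a_2|+|a_3|,|b|)/2}\,y^{|a_2|+|a_3|}\;a_1\,b\,S(a_2)\otimes a_3 .$$
In terms of the twisted adjoint action $a\triangleright b=\sum q^{(a_2,b)/2}y^{|a_2|}a_1bS(a_2)$, this is
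$$\check R(a\otimes b)=\sum q^{(a_2,b)/2}\,y^{|a_2|}\,(a_1\triangleright b)\otimes a_2.$$

At a negative half-turn, the right strip splits into three parts, whose order is reversed by negative crossings. The second and third parts pass over the left strip and the understrand, and the second makes a negative half-twist. The operator is
$$a\otimes b\mapsto\sum q^{-[(|a|,|b_2|+|b_3|)+\sum_{i<j}(b_i,b_j)]/2}\,y^{-|b_2|-|b_3|}\;b_3\otimes S^{-1}(b_2)\,a\,b_1 .$$
This equals $y^{-|b|}\sum q^{-[(a,b)+(b_1,b_2)]/2}\,b_2\otimes(S^{-1}b_1\triangleright a)$, which is $\check R^{-1}(a\otimes b)$ by the antipode axiom.

No strip crosses the extra step in the first position. Writing $\check R_{\rm br}$ for the operator of the whole braid, we get
$$P_v(y,1)=y^{(w-n+1)\rho}\sum_bq^{-(\rho,|b|)}\,\big\langle(1\otimes b)^*,\ \check R_{\rm br}(1\otimes b)\big\rangle,\tag{5.1}$$
where $b$ runs over a homogeneous basis of $\mathsf u^{\otimes(n-1)}$.

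**Step 2: The quantum group.** We use the description of the quantum group as a double [Maj99, Ros98]. Weight-graded Yetter–Drinfeld modules over $\mathsf u$ are weight modules over the small quantum group, and their braiding is given by its $R$-matrix. The action gives the lowering operators, and the coaction gives the raising operators.

Put $y=q^{-\lambda}$. Let $V$ be $\mathsf u$ with coaction $\Delta$ and action $\triangleright$, and give $b$ the weight $\lambda-|b|$. Define $\partial_i$ by $\Delta b=1\otimes b+\sum\theta_i\otimes\partial_ib+\cdots$. Then
$$\partial_i(\theta_j\triangleright b)-q^{(\alpha_i,\alpha_j)/2}\,\theta_j\triangleright\partial_ib=\delta_{ij}\big(1-q^{(\alpha_i,|b|-\lambda)}\big)b .$$
This is the Yetter–Drinfeld condition on generators. So $V$ is a module over the small quantum group, and $1\in V$ is a highest weight vector of weight $\lambda$. Its braiding is
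$$a\otimes b\mapsto\sum q^{(|a_2|-\lambda,\,|b|-\lambda)/2}\,(a_1\triangleright b)\otimes a_2 .$$
This is $q^{(\lambda,\lambda)/2}\check R$, conjugated by the diagonal operator that multiplies an element $b$ in the $k$-th factor by $q^{k(\lambda,|b|)/2}$.

The framing correction is $q^{-w(\lambda,\lambda+2\rho)/2}$, and each closed strand carries the pivotal factor $q^{(\rho,\lambda-|b|)}$. Hence (5.1) is the eigenvalue, on the vector $1$, of the invariant of the $0$-framed long knot colored by $V$.

The invariant of a long knot is natural in the module. Every highest weight vector of weight $\lambda$ is the image of the generator of the same induced module. So the eigenvalue depends only on $\lambda$. We may therefore compute it in Lusztig's integral form of the irreducible representation, specialized at $q=\omega$. There the generic $R$-matrix specializes to that of the small quantum group, because the terms containing an $r$-th power of a root vector vanish. The eigenvalue is thus $J_\lambda(K;\omega)$. ∎

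### 5.2. Proofs of the main theorems

*Proof of Theorem A.* Use Proposition 3.2. At $y=\omega^{-\lambda}$ and $t=1$, its denominator is $D(1,1)=\varepsilon^{|\Delta_+|}\neq0$. So the value of $\Phi_v$ is $P_v(\omega^{-\lambda},1)$. By Theorem 4.7 and Proposition 5.1, this equals $J_\lambda(K;\omega)$. ∎

*Proof of Theorem B.* Rationality and regularity follow from Proposition 3.3 and $D(1,1)=\pm1$. Fix a prime $p>3$. The same two facts show that
$$G(q)=\sum_d\Phi_{v,d}(q^{-\lambda},1)(q-1)^d$$
lies in $\mathbb Z_p[[q-1]]$.

Let $\omega$ have order $r=p^k$, and put $\pi=\omega-1$. By Proposition 3.2, for every $m$,
$$\sum_{d<m}\Phi_{v,d}(y,t)\,\pi^d\equiv\varepsilon^{|\Delta_+|}P_v(y,t)/D(y^r,t^r)\pmod{\pi^m}$$
as power series in $t$. Clearing denominators gives a congruence of polynomials, in which we may put $t=1$ and $y=\omega^{-\lambda}$. The denominators become units of $\mathbb Z_p[\omega]$. Letting $m\to\infty$ and using Theorem A gives $G(\omega)=J_\lambda(K;\omega)$.

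By Weierstrass preparation, a nonzero element of $\mathbb Z_p[[q-1]]$ vanishes at only finitely many roots of unity of $p$-power order. Hence $G=J_\lambda(K;q)$. ∎

*Proof of Theorem C.* Only finitely many colorings contribute to each monomial in $y$. With Lemma 2.3, this proves the first assertion.

Next we apply the bifurcation argument of [Par26]. The flows transverse to the pages of a given fibration form a convex set, on which $C_v$ is constant. Along a generic path, the loops of bounded period change by isotopies, saddle-node bifurcations and period-doubling bifurcations [Bru70].

Near a bifurcation, the loops involved lie in a center manifold, which is an annulus or a Möbius band. For the hyperbolic loops this band induces the prescribed framing. By Lemma 2.3 we may use it for the elliptic loops too. The powers of $q$ and $y$ then depend only on the total color in the band, with a doubled loop counted twice. Invariance follows from the identities
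$$\frac{1-x^\alpha}{1-x^\alpha}=1,\qquad\frac{1-x^\alpha}{1-x^{2\alpha}}=\frac1{1+x^\alpha},\qquad\frac{1-x^{2\alpha}}{1+x^\alpha}=1-x^\alpha,$$
multiplied over $\alpha\in\Delta_+$.

So we may choose the flow. A page is a half-plane with handles. Near its edge and near infinity, the return map is a translation in $z$. Choose a gradient field on the page that has only saddles and equals $\partial_z$ in this region. Let $F_+=\{z\ge z_0\}$ with $z_0$ large. Insert a long run of the gradient flow, cut off very close to the edge and very far out.

Points of $F_+$ escape forward, and points outside $F_+\cup R$ escape backward. So Section 2.2 gives a Markov flow transverse to the pages. Its rectangles lie in one page, so $|\gamma|=\operatorname{lk}(\gamma,K)$. Its matrix $M(1)$ represents $\varphi_*$, so the two definitions of $\varepsilon$ agree.

For this flow, $\Phi_v/C_v$ is a power series in the products $ty^{\alpha_i}$. Hence the coefficient of $(q-1)^d$ in $\Phi_v(y,q,1)$ is the expansion of the rational function $\Phi_{v,d}(y,1)$ at $y^{\alpha_i}=0$. By Theorem B, these functions form the MMR expansion. A Laurent polynomial is determined by its expansion at $q=1$, so the series depends only on $K$ and $\mathfrak g$. ∎

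**Remark 5.2.** In [Par26] the flow lives on the knot exterior, whose boundary is a sink. Such a flow extends to one of ours with one more flow loop, a positive hyperbolic meridian. This loop links no flow loop, and it has $\operatorname{rot}=1$. Put $x^\mu=q^{-(\rho,\mu)}y^\mu$. The meridian then contributes the factor $\prod_\alpha(1-x^\alpha)^{-1}$. The framing used in [Par26] differs from ours by $\operatorname{lk}(\cdot,K)$, which is absorbed by the same change of variable. So for $\mathfrak{sl}_2$, Park's count is $(1-x)\Phi_v$ up to a monomial.

**Example 5.3.** The second flow for the right-handed trefoil in [Par26, §3.4] has two loops. One is elliptic and links $K$ twice. The other is negative hyperbolic, has self-linking $\frac32$, and links $K$ three times. They link each other once. Give them the colors $\kappa_2$ and $\kappa_3$. In the variable $x$, the exponent of $q$ is
$$\tfrac34(\kappa_3,\kappa_3)+(\kappa_2,\kappa_3)+\tfrac12(\rho,\kappa_3)+(\rho,\kappa_2).$$
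Since $(\kappa_2,\kappa_2)=2(\rho,\kappa_2)$, this equals $\frac1{12}(\mu,\mu+2\rho)$ with $\mu=2\kappa_2+3\kappa_3$. So for every $\mathfrak g$, up to a monomial and the meridian factor, the count is obtained from
$$\prod_{\alpha\in\Delta_+}\frac{1-x^{2\alpha}}{1+x^{3\alpha}}\qquad\text{by the substitution}\qquad x^\mu\mapsto q^{(\mu,\mu+2\rho)/12}\,x^\mu .$$
This is the familiar Gaussian form of the torus knot series [Par20]. For $\mathfrak{sl}_2$ it gives $1-qx^2-q^2x^3+q^5x^5+q^7x^6-\cdots$.
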